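\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\E{\mathbb E}\def\A{\mathcal A}\def\cR{\mathcal R}\def\cZ{\mathcal Z}
\def\cE{\mathcal E}\def\cI{\mathcal I}\def\eps{\varepsilon}\def\n{\mathbf n}
\def\D{\mathrm D}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\begin{abstract}
Let $Q$ be a translation invariant quadratic form of rank at least three with a nonsingular rational zero. We prove that if $\A\subset\{1,\dots,X\}$ contains no zero of $Q$ with pairwise distinct coordinates, then
\[|\A|\ll_Q X\exp\big(-\log X/(\log\log X)^{250}\big).\]
The condition on the rank cannot be weakened. We obtain $|\A|\ll_Q X^{1-c}$ for a class of forms which includes generic indefinite forms in $7$ variables, and all the forms in $8$ variables for which Pei, Tan, Zhang and Zhao proved a doubly logarithmic bound in the primes.
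\end{abstract}

\title[Translation invariant quadratic forms]{Translation invariant quadratic forms of rank at least three and dense sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Write $[X]=\{1,\dots,X\}$. By Roth's theorem \cite{Roth}, a subset of $[X]$ without three-term progressions has density $o(1)$. By Behrend's construction \cite{Behrend}, its density can be as large as $\exp(-O(\sqrt{\log X}))$.

We study the same question for a quadratic form $Q(x)=x^TMx$, where $M\in\mathrm{Mat}_s(\Q)$ is symmetric and $Q$ is translation invariant, that is, $M\mathbf 1=\mathbf 0$. Call a set \emph{$Q$-free} if it contains no pairwise distinct $x_1,\dots,x_s$ with $Q(x)=0$. Keil \cite{Keil,Keil2} bounded the density of $Q$-free sets by $(\log\log X)^{-c}$ for indefinite forms in at least $17$ variables, and by $(\log X)^{-c}$ when $M$ has an off-diagonal block of rank five. Zhao \cite{Zhao19,Zhao22} reduced the number of variables and treated dense sets of primes. Starting from Green's work \cite{Green} on prime solutions, Pei, Tan, Zhang and Zhao recently proved the following.

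\begin{theorem}[\cite{PTZZ}]\label{old}
Let $Q=x^Tax+x^Tby+y^Tcy$, with $a,b,c\in\mathrm{Mat}_4(\Z)$ and $a,c$ symmetric, be translation invariant and indefinite. Suppose that $\det ab\ne0$ and that $b^{-1}ab^{-T}c$ has four distinct eigenvalues. Then a $Q$-free set of primes in $[X]$ has relative density $\ll_Q(\log\log X)^{-c'}$, with $c'>0$ absolute.
\end{theorem}

Two other recent results bear on this. A preprint of OpenAI \cite{OAP} gives the density bound $\exp(-c_k(\log X)^{\eps_k})$ for sets without $k$-term progressions. This applies to $Q$-free sets whenever $Q$ has a rational zero with distinct coordinates, but by Behrend's example no exponent above $1/2$ can be reached in this way. Lott, Magyar and Ponagandla \cite{LMP} obtained a power saving for the quadratic system describing similar simplices in high dimension, where the major arc sums converge absolutely. We are concerned with the range where they do not.

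\begin{definition}
A translation invariant form $Q$ is \emph{admissible} if $\rk M\geqslant3$ and there is $x\in\Q^s$ with $Q(x)=0$ and $Mx\ne\mathbf0$.
\end{definition}

By Meyer's theorem, every indefinite translation invariant form of rank at least five is admissible. Admissible forms exist for all $s\geqslant4$. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $Q$ is admissible and $X\geqslant 16$. Then every $Q$-free set $\A\subset[X]$ satisfies
\[|\A|\ll_Q X\exp\Big(-\frac{\log X}{(\log\log X)^{250}}\Big).\]
\end{theorem}

This covers every translation invariant quadratic equation which does not reduce to linear ones: if $Q$ is not admissible, its rational zeros form one or two linear subspaces. The bound fails for the rank two form $(x_1-2x_2+x_3)(x_2-2x_3+x_4)$, even for sets of primes, as one sees from a suitable translate of Behrend's set.

Often the factor $(\log\log X)^{250}$ can be removed. For a partition $[s]=I\cup J$, let $\varrho$ be the rank of the block $M_{I,J}$ and put
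\[\iota(I,J)=\varrho+1[\rk M_{I,[s]}>\varrho]+1[\rk M_{J,[s]}>\varrho].\]

\begin{theorem}\label{power}
Suppose that $Q$ is admissible and $\iota(I,J)\geqslant4$ for some partition. Then there is $c=c(Q)>0$ such that every $Q$-free set $\A\subset[X]$ satisfies $|\A|\ll_QX^{1-c}$.
\end{theorem}

In particular, the relative density in Theorem \ref{old} is $\ll_QX^{-c}$, and the conditions on $a$ and on the eigenvalues can be replaced by $\rk M\geqslant5$. Theorem \ref{power} also applies to generic indefinite translation invariant forms in $7$ variables. We expect a fixed power saving for all admissible forms, but we have not proved this.

In order to prove these theorems, we must bound from below a singular series weighted by $\A$. The local factor at $p$ is only within $p^{-\gamma}$ of its mean, where $\gamma=1/2$ in Theorem \ref{main} and $\gamma=1$ in Theorem \ref{power}. We do not try to make $\A$ equidistributed to this accuracy. Instead we find a subset whose residues modulo different primes, though biased, are nearly independent, and we expand the series about the product of its own marginal distributions. In effect this replaces $\sum p^{-\gamma}$ by $\sum p^{-2\gamma}$. The key estimate is Proposition \ref{key}.

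Several ingredients are adapted from earlier work. Section \ref{secmajor} uses the degree lowering method of Peluse and Prendiville \cite{Pel,PP}, and Fourier lifts as in \cite{GS,OSq}; a moment bound like \eqref{Fmom} appears in \cite{OSq}. Sections \ref{secprod} and \ref{seclarge} follow the ideas of global hypercontractivity \cite{KLLM,KLM} and its arithmetic form due to Green and Sawhney \cite{GS}. Section \ref{secext} adds an entropy term to the induction on scale of \cite{LMP,OSq}. The property so obtained is a form of entropic independence \cite{AJKPV}, and Section \ref{secmed} is related to the conditioning argument of \cite{RT}.

Throughout, $c$, $C$ and implied constants depend only on $Q$. Averages and norms refer to uniform probability measure unless we say otherwise, $c_q(\cdot)$ is Ramanujan's sum, and $\chi$ is the Legendre symbol modulo $p$.

\section{Local distribution of a family of solutions}

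We may assume that $M$ is integral. We may also assume that it has no zero row, since variables absent from $Q$ can be given unused values from $\A$. Write $\langle x,x'\rangle=x^TMx'$ and $Q_i=\partial Q/\partial x_i$. Since $\rk M\geqslant3$, the form $Q$ is absolutely irreducible, and remains so modulo large primes.

For Theorem \ref{power} we put $\gamma=1$ and fix a partition with $\iota\geqslant4$. For Theorem \ref{main} we put $\gamma=1/2$ and use the following partition.

\begin{lemma}\label{part}
If $s\geqslant5$, some partition has $\iota\geqslant3$. If $s=4$, then after relabelling we may take $I=\{1,2\}$, $J=\{3,4\}$ with $\det M_{J,J}\ne0$.
\end{lemma}
\begin{proof}
In $E=\Q^s/\ker M$ the standard vectors $e_i$ are nonzero, span $E$ and have sum zero. Let $E_I$ be the span of those with $i\in I$, so that $\dim E_I=\rk M_{I,[s]}$.

Let $s\geqslant5$. We can choose $J$ with $|J|=\dim E_J=2$ and $\dim E_I\geqslant3$. Indeed, if $\dim E\geqslant4$ then any independent pair will do. If instead $e_1,e_2,e_3$ is a basis, take an independent pair among the other vectors. If there is none, these vectors are all multiples of $e_1+e_2+e_3$, and we take $J=\{1,4\}$. Now $E_I+E_J=E$ and $E_I\cap E_J\ne0$, so $E_I$ and $E_J$ are not orthogonal. Thus $\varrho\in\{1,2\}$, and $\iota\geqslant 3$ in both cases.

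Let $s=4$. The binary form $Q(e_4)Q(x)-\langle e_4,x\rangle^2$ on $E/\Q e_4$ is nonzero, so it cannot vanish on the three distinct lines spanned by $e_1,e_2,e_3$.
\end{proof}

If $\rk M_{I,[s]}>\varrho$, there is an integer vector $t$ supported on $I$ with
\begin{equation}\label{extra}
\langle t,e_j\rangle=0\quad(j\in J),\qquad Mt\neq\mathbf 0,
\end{equation}
and similarly with $I$ and $J$ interchanged.

\begin{lemma}\label{curv}
There are $i,i'\in I$ and $j,j'\in J$ such that
\[\Delta(x)=\langle Q_{i'}e_i-Q_ie_{i'},\,Q_{j'}e_j-Q_je_{j'}\rangle\]
does not vanish identically on $Q=0$. If $\gamma=1$, they can be chosen to avoid any given index.
\end{lemma}
\begin{proof}
Let $x$ be a generic complex zero. The vectors $Q_{i'}e_i-Q_ie_{i'}$ span $T_I=\C^I\cap x^\perp$. The pairing of $\C^I$ with $\C^J$ has rank $\varrho$. Restricting it to $T_I$ lowers the rank by at most one, and not at all if $t$ exists, because then $\C^I=T_I\oplus\C t$. So the pairing of $T_I$ with $T_J$ has rank at least $\iota-2$. Deleting an index lowers this by at most one. If $s=4$, then $T_I$ and $T_J$ are lines in $x^\perp\subset E\otimes\C$ different from $\C x$. They are not orthogonal, since $x^\perp/\C x$ is a nondegenerate line.
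\end{proof}

Since $Q$ is admissible, the hyperplane $x_1=0$ has a rational basis of integer vectors $a_1,\dots,a_{s-1}$ such that $Q(z\mathbf1+\sum u_ia_i)$ is a constant multiple of $u_1u_2-q(u_3,\dots,u_{s-1})$, with $q$ integral and nonzero. For $\n=(d,\ell,w_3,\dots,w_{s-1})$ define
\[P(\n)=d\Big(\ell^2a_1+q(w)a_2+\ell\sum_{i\geqslant3}w_ia_i\Big).\]
The points $z\mathbf1+P(\n)$ lie on $Q=0$ and are Zariski dense there. We have $P_1=0$, and $P_2,\dots,P_s$ are linearly independent cubic forms.

Let $\mu_p$ be the distribution of $z\mathbf1+P(\n)$ for $(z,\n)$ uniform in $\Z_p^s$. Let $\mu_\infty$ be its distribution when $z$ and $\n$ are independent real variables with smooth compactly supported densities $\omega_0$ and $\omega_1$. We choose these so that on their support $d\ell\Delta\ne0$ and the coordinates of $z\mathbf1+P(\n)$ are distinct points of $(0,1)$. Let $\mu_{p,j}$ be the density of $\mu_p$ modulo $p^j$, and $\mu_{\infty,j}$ the density of $\mu_\infty$ averaged over dyadic cubes of side $2^{-j}$. In estimates at the place $\infty$, the letter $p$ stands for $2$.

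\begin{definition}\label{small}
A signed measure or density $\Theta$ on $\Z_p^s$ or $(0,1]^s$ is \emph{$\lambda$-small} if $\Theta=\Theta'+\Theta''$, where
\begin{equation}\label{bil}
\Big|\int G(x_I)H(x_J)\,d\Theta'\Big|\leqslant\lambda\|G\|_2\|H\|_2
\end{equation}
for all step functions $G,H$, and $\Theta''$ has total variation at most $\lambda$ and is invariant under $x\mapsto x+z\mathbf1$. At $\infty$ we require $\Theta''=0$.
\end{definition}

Smallness is preserved by averaging over residue classes or dyadic cubes. Note that the one-variable marginals of $|\Theta''|$ are uniform. The purpose of this section is to prove the following.

\begin{proposition}\label{local}
There are $k\in\mathbb N$ and $c_0>0$ such that:

(i) For every place $p$ and all $j>k$, $\mu_{p,j}-\mu_{p,j-1}$ is $p^{-2-c_0j}$-small.

(ii) For sufficiently large primes $p$, $\mu_{p,k}-1$ is $O(p^{-\gamma})$-small.

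(iii) For sufficiently large $p$, each $v$, and $1$-bounded functions $g_w$, the function
\[\E\Big[(\mu_{p,k}-1)\prod_{w\ne v}g_w(x_w)\,\Big|\,x_v\Big]\]
has $L^2$ norm $O(p^{-\gamma})$. It is pointwise $O(1/p)$ if all but one of the $g_w$ equal $1$. If $\gamma=1$, it is always pointwise $O(p^{-1/2})$.
\end{proposition}

We need three lemmas. The first is used only when $s=4$; it is closely related to the estimates for Soto-Andrade sums in \cite{Katz}.

\begin{lemma}\label{conic}
Let $p$ be odd, $\alpha\in\F_p$, and let $h$ be a nondegenerate binary quadratic form over $\F_p$. The matrix $\mathsf M(v,u)=\chi((u-\alpha v)^2-h(v,1))$ has operator norm $O(\sqrt p)$.
\end{lemma}
\begin{proof}
Write $h_v=h(v,1)$ and delete the at most two rows with $h_v=0$. Every remaining row has sum $-1$. The matrix $\mathsf H(u,t)=\chi(u-t)$ satisfies $\mathsf H\mathsf H^T=p\,\mathrm{Id}-\mathbf1\mathbf1^T$, so it suffices to prove $\|\mathsf{MH}\|\ll p$. We have
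\[(\mathsf{MH})(v,t)=\sum_u\chi((u^2-h_v)(u-m)),\qquad m=t-\alpha v.\]

Equip $\F_p^3$ with the form $(x,x)=h(x_1,x_2)+\eps x_3^2$, where $\eps$ is $1$ or a fixed nonresidue. Put $a_v=ve_1+e_2$. For each $t$, at least one of the two choices of $\eps$ admits a vector $b_t$ with $(b_t,e_1)=-\alpha$, $(b_t,e_2)=t$ and $(b_t,b_t)=1$. We treat the two resulting classes of columns separately. Thus $(a_v,a_v)=h_v$ and $(a_v,b_t)=m$.

The form $(a_v,x)(b_t,x)+\tau(x,x)$ has determinant $\det(\cdot,\cdot)\,\tau((\tau+m/2)^2-h_v/4)$. If $m^2\neq h_v$, its rank is at least two for every $\tau$. We expand $\chi$ and the condition $(x,x)=0$ in additive characters and evaluate the Gauss sums. The forms of rank two contribute zero, and we obtain
\[\frac1{p-1}\sum_{(x,x)=0}\chi((a_v,x)(b_t,x))=\pm\sum_\tau\chi\big(\tau((2\tau+m)^2-h_v)\big)=\pm(\mathsf{MH})(v,t),\]
with signs independent of $v$ and $t$. Each row and column has at most two entries with $m^2=h_v$. Hence, up to a matrix of norm $O(p)$, our block of $\mathsf{MH}$ is $\pm\mathsf M_1\mathsf M_2^T$, where
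\[\mathsf M_1(v,x)=\chi(v+(e_2,x)),\qquad \mathsf M_2(t,x)=\chi((b_t,x)),\]
and $x$ runs over $\mathcal K=\{x:(x,x)=0,\ (e_1,x)=1\}$. Since $x\mapsto(e_2,x)$ is at most two-to-one on $\mathcal K$, we have $\|\mathsf M_1\|\leqslant\sqrt{2p}$.

The stabiliser $\mathcal T$ of $e_1$ in the special orthogonal group is a one-dimensional torus or additive group. It acts simply transitively on $\mathcal K$, and freely on the vectors not parallel to $e_1$. Apart from at most two, the vectors $b_t$ therefore lie in $O(1)$ free orbits. The matrix $\chi((b,x))$ belonging to one orbit is a convolution, with singular values $|\sum_{g\in\mathcal T}\psi(g)\chi((b,gx_0))|$ for the characters $\psi$ of $\mathcal T$. The line $b^\perp$ meets the conic $(x,x)=0$ in two distinct geometric points, which are not both on $e_1^\perp$. So $g\mapsto(b,gx_0)$ has a simple zero, and Weil's bound for character sums on curves (see \cite{Del}) shows that each sum is $O(\sqrt p)$. Thus $\|\mathsf M_2\|\ll\sqrt p$.
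\end{proof}

\begin{lemma}\label{level1}
For large $p$, the function $c_p(Q(x))$ is $O(p^{-\gamma})$-small, with both parts periodic modulo $p$.
\end{lemma}
\begin{proof}
Suppose first that $\iota\geqslant3$. If there is a vector $t$ as in \eqref{extra}, we put into $\Theta''$ the part of $c_p(Q)$ on $\langle t,x\rangle\equiv0$, which has mass $O(1/p)$. We may then suppose that $G$ vanishes on this hyperplane, and we set
\[G_a(x_I)=\E_{h\in\F_p}G(x_I+ht)e_p(aQ(x_I+ht)).\]
On each line in direction $t$ meeting the support of $G$, the function $Q$ is at most two-to-one. Hence $\sum_a\|G_a\|_2^2\leqslant2\|G\|_2^2$. If there is no such $t$, set $G_a=Ge_p(aQ)$, so that $\sum_a\|G_a\|_2^2=p\|G\|_2^2$. Define $H_a$ similarly. The integral in \eqref{bil} is
\[\sum_{a\ne0}\E\, G_a(x_I)H_a(x_J)e_p(2a\langle x_I,x_J\rangle)\ll p^{-\varrho/2}\sum_a\|G_a\|_2\|H_a\|_2\ll p^{1-\iota/2}\|G\|_2\|H\|_2.\]

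Now let $s=4$, and let $Q^*$ be the dual form on $\sum\xi_i=0$. Evaluating Gauss sums gives $c_p(Q(x))=\pm p^{-1}\sum_\xi\chi(Q^*(\xi))e_p(\xi\cdot x)$. Write $\xi=(u,\sigma-u,v,-\sigma-v)$. Since $\det M_{J,J}\ne0$, the coefficient of $u^2$ in $Q^*$ is nonzero. So $Q^*$ is a multiple of $(u-\alpha v-\alpha'\sigma)^2-h(v,\sigma)$ with $h$ nondegenerate. By Parseval's identity it suffices to bound, for each $\sigma$, the matrix $(\chi(Q^*))_{u,v}$ by $O(\sqrt p)$.

For $\sigma\ne0$ this is Lemma \ref{conic}. If $\sigma=0$ and $h(1,0)\ne0$, the matrix is a function of $u/v$ apart from one row and column, and Weil's bound applies to its eigenvalues. If $\sigma=h(1,0)=0$, the matrix is $\pm(1-1[u=\alpha v])$. The second term has norm at most $\sqrt p$. The first contributes $\pm p1[x_1=x_2,\,x_3=x_4]$, which we put into $\Theta''$.
\end{proof}

\begin{lemma}\label{deep}
Let $l\geqslant2$, $a\geqslant1$ and $h=\lfloor l/2\rfloor$. Let $\omega$ have period $p^h$ and be supported where $p^a\nmid2\Delta$. Then $\omega\,c_{p^l}(Q)$ satisfies \eqref{bil} with $\lambda=8p^{a-1-h}\|\omega\|_\infty$, even if all variables other than $x_i,x_{i'},x_j,x_{j'}$ are fixed.
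\end{lemma}
\begin{proof}
Fix the other variables. Put $\widehat G(x_I,\xi)=\E_{x'}G(x_I+p^{l-h}x')e(\xi\cdot x'/p^h)$ for $\xi\in(\Z/p^h\Z)^2$, so that $\E\sum_\xi|\widehat G|^2\leqslant\|G\|_2^2$. Replacing $x$ by $x+p^{l-h}x'$ and averaging, we bound the integral by
\[p^l\int_{t\in\Z_p^\times}\int|\omega|\,1[p^{l-h}\mid Q]\,|\widehat G(x_I,t\nabla_IQ)\widehat H(x_J,t\nabla_JQ)|\,dx\,dt.\]
For fixed $x_I$, the map $(x_j,x_{j'},t)\mapsto(Q,tQ_i,tQ_{i'})$ has Jacobian $-2t\Delta$. By B\'ezout's theorem it is at most $8$-to-one where the Jacobian is nonzero. So the points of the support with $p^{l-h}\mid Q$ and $t\nabla_IQ\equiv\xi$ have measure at most $8p^{a-1}p^{-l-h}$. The same holds with $I$ and $J$ interchanged, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Away from its singular points, the quadric carries the measure $\delta(Q)=\sum_{l\geqslant0}c_{p^l}(Q)\,dx$, which is a multiple of $|u_1|_p^{-1}dz\,du_1\,du_3\cdots du_{s-1}$. Given the valuations $\alpha,\beta$ of $d,\ell$, the coordinates $z$, $u_1$ and $u_i$ ($i\geqslant3$) are independent and uniform on $\Z_p$, $p^{\alpha+2\beta}\Z_p^\times$ and $p^{\alpha+\beta}\Z_p$. Therefore the part of $\mu_p$ on which $p^a\nmid2d\ell\Delta$ equals $\omega\,\delta(Q)$, where $\omega$ has period and size at most $p^{Ca}$. The remaining part has mass $O(p^{-ca})$, since $d\ell\Delta$ is a nonzero polynomial in $\n$. Take $a=\lfloor j/(10C)\rfloor$. The terms with $l<j$ do not contribute to $\mu_{p,j}-\mu_{p,j-1}$, and Lemma \ref{deep} bounds the others by $O(p^{-j/5})$. This gives (i) at the finite places, if $k$ is large.

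Similarly $\mu_\infty=\omega(x)\int e(tQ(x))\,dt$, with $\omega$ smooth and compactly supported in $\Delta\neq0$. This is the condition of nonvanishing rotational curvature in the four chosen variables. So the smooth dyadic piece $|t|\asymp\lambda$ satisfies \eqref{bil} with constant $O(\lambda^{-1/2})$; see \cite[Ch.~XI, \S3]{Stein}. The part $|t|\ll\lambda$ has Lipschitz constant $O(\lambda^2)$. Hence $\mu_{\infty,j}-\mu_{\infty,j-1}$ is $O(\lambda^22^{-j}+\lambda^{-1/2})$-small, and we take $\lambda=2^{j/3}$.

For large $p$, the case $a=1$ above has $\omega=(1-1/p)1[p\nmid u_1\Delta]$. Thus
\[\mu_p-1=c_p(Q)+\sum_{l\geqslant2}1[p\nmid u_1\Delta]\,c_{p^l}(Q)+\Theta'',\]
with $\Theta''$ translation invariant and of mass $O(1/p)$. Lemmas \ref{level1} and \ref{deep} give (ii), and hence the $L^2$ bound in (iii). The second bound in (iii) holds because $x_w-x_v$ is independent of $x_v$, and is $d$ times a quantity which is a unit with probability $1-O(1/p)$. If $\gamma=1$, choose $\Delta$ avoiding the index $v$. Fixing $x_v$ then costs nothing in Lemma \ref{deep}, and at most $p^{1/2}$ in Lemma \ref{level1}.
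\end{proof}

\section{Two inequalities on product spaces}\label{secprod}

A real function $g$ on a finite product of probability spaces has an orthogonal decomposition $g=\sum_Tg_T$, where $g_T$ depends only on the coordinates in $T$ and has mean zero in each of them. We write $g(x_U,\cdot)$ for the function obtained by fixing the coordinates in $U$.

\begin{lemma}\label{ros}
For $t\geqslant2$,
\[\|g\|_t^t\leqslant\sum_U\E_{x_U}\Big(\sum_{T\supseteq U}(4t)^{|T|+|U|}\|g_T(x_U,\cdot)\|_2^2\Big)^{t/2}.\]
\end{lemma}
\begin{proof}
For vectors $a,\phi$ in a real Hilbert space with $|a|=1$, Taylor's formula gives
\begin{equation}\label{taylor}
|a+\phi|^t\leqslant1+t(a,\phi)+2t^2|\phi|^21[t|\phi|\leqslant1]+(2t|\phi|)^t1[t|\phi|>1].
\end{equation}
Hence, for any $a$ and any random $\phi$ of mean zero,
\[\E|a+\phi|^t\leqslant(|a|^2+4t\E|\phi|^2)^{t/2}+(2t)^t\E|\phi|^t.\]
The first term is again the $t$-th power of a Hilbert space norm, that of $(a,\sqrt{4t}\,\phi)$. So we may apply the inequality to each coordinate in turn.
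\end{proof}

\begin{lemma}\label{hyp}
Let $r\geqslant2$, $0<\delta\leqslant1$ and $0\leqslant6r\rho_p\leqslant\delta$. Let $\mathrm T=\prod_p(\E_p+\rho_p(1-\E_p))$, where $\E_p$ averages the coordinate $p$. Then for $g\geqslant0$,
\[\|\mathrm Tg\|_r^r\leqslant\sum_U\prod_{p\in U}(2r\rho_p)^r\;\E_{x_U}\|g(x_U,\cdot)\|_{1+\delta}^r.\]
\end{lemma}
\begin{proof}
In one variable let $g=1+\phi$ with $\E\phi=0$. By \eqref{taylor},
\[\E(1+\rho\phi)^r\leqslant1+2r\rho\,\E\min(\phi^2,|\phi|)+(2r\rho)^r\E g^r.\]
On the other hand,
\[\|g\|_{1+\delta}^r\geqslant\E g^{1+\delta}\geqslant1+\delta\,\E(g\log g-g+1)\geqslant1+\tfrac\delta3\E\min(\phi^2,|\phi|).\]
This proves the case of one variable. Apply it to the first coordinate. The remaining factors $\mathrm T'$ of $\mathrm T$ satisfy $\|\mathrm T'g\|_{L^{1+\delta}(x_1)}\leqslant\mathrm T'\|g\|_{L^{1+\delta}(x_1)}$, so we may continue by induction.
\end{proof}

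\section{Reduction to the major arcs}\label{secmajor}

Let $N$ be large, and choose $\n\in\Z^{s-1}$ with probability proportional to $\omega_1(\n/N^{1/3})$. For functions on $\Z/N\Z$ put
\[\Lambda(f_1,\dots,f_s)=\E_{z}\E_\n\prod_vf_v(z+P_v(\n)).\]
Call $\xi\in N^{-1}\Z/\Z$ \emph{$H$-major} if $\|q\xi\|\leqslant H/N$ for some $1\leqslant q\leqslant H$. There are $O(H^2)$ such frequencies.

\begin{lemma}\label{inverse}
Let $0<\delta\leqslant1/2$. If the $f_v$ are $1$-bounded and $|\Lambda(f_1,\dots,f_s)|\geqslant\delta$, then each $f_v$ has a Fourier coefficient of size at least $\delta^{O(1)}$ at a $\delta^{-O(1)}$-major frequency.
\end{lemma}
\begin{proof}
In this proof \emph{large} means at least $\delta^{O(1)}$, and \emph{major} means $\delta^{-O(1)}$-major. We may assume $N\geqslant\delta^{-C}$. For any fixed $\n_0$ we may replace $\n$ by $\n+t\n_0$, averaged over $t\leqslant H=c\delta N^{1/3}$, with an error of at most $\delta/2$. The coefficient of $t^3$ in $P_v(\n+t\n_0)$ is $P_v(\n_0)$. We use this in two ways.

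First, we quote the following case of \cite[Theorem 1.6]{KKL}. Let $p_1=0,p_2,\dots,p_s\in\Z[t]$ have degree at most three, coefficients of size at most $V$, and distinct coefficients $\beta_v$ of $t^3$. Let $C\delta^{-C}\leqslant H\leqslant(N_0/V)^{1/3}$. If $1$-bounded functions supported on $[N_0]$ satisfy $|\sum_z\E_{t\leqslant H}\prod f_v(z+p_v(t))|\geqslant\delta N_0$, then the normalised box norm of each $f_v$ along the progressions $(\beta_v-\beta_w)[-H^3,H^3]$, $w\ne v$, each repeated $O(1)$ times, is $\gg\delta^{O(1)}$. The constants depend only on $s$. We apply this to the periodic extensions of the $f_v$, with the $P_v(\n_0)$ distinct, and let $N_0\to\infty$. The progressions have density $\gg\delta^3$ in $\Z/N\Z$. So by the Cauchy--Schwarz inequality,
\begin{equation}\label{gowers}
\text{if $|\Lambda|$ is large, then every $\|f_v\|_{U^{O(1)}(\Z/N\Z)}$ is large.}
\end{equation}

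Second, for $1\leqslant j<s$ let $(*_j)$ be the following statement: if $f_{j+1},\dots,f_s$ are characters and $|\Lambda|$ is large, then their frequencies $\xi_v$ are major. For $j=1$, the average $|\E_\n e(\sum_{v\geqslant2}\xi_vP_v(\n))|$ is large. By Weyl's inequality \cite[Lemma 4.4]{GT}, the leading coefficient $\sum\xi_vP_v(\n_0)$ is major for each fixed $\n_0$. Since $P_2,\dots,P_s$ are linearly independent, $(*_1)$ follows.

Now let $2\leqslant j\leqslant s$ and assume $(*_{j-1})$. Suppose that $f_{j+1},\dots,f_s$ are characters and $|\Lambda|$ is large. We claim that $|\Lambda|$ stays large when $f_j$ is replaced by a suitable character; this implies $(*_j)$. Put
\[g=\E_\n g_\n,\qquad g_\n(x)=\prod_{v\ne j}f_v(x+P_v(\n)-P_j(\n)).\]
We need $\|g\|_{U^2}$ to be large. Replacing $f_j$ by $\overline g$ gives the large value $\|g\|_2^2$, so some Gowers norm of $g$ of bounded degree is large by \eqref{gowers}. It suffices to pass from $U^{t+2}$ to $U^{t+1}$ for $t\geqslant1$.

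Write $\partial_h$ for the iterated multiplicative derivative. If $\|g\|_{U^{t+2}}$ is large, there are frequencies $\phi(h)$ such that $|\E_x\partial_hg(x)e(\phi(h)x)|$ is large for all $h$ in a set $\mathcal H\subset(\Z/N\Z)^t$ of large density. Average over $\mathcal H$ with suitable phases, and expand the factor $g(x+h_1+\dots+h_t)$ as an average over $\n$. Every other factor of $\partial_hg$ is independent of some $h_i$. After $t$ applications of the Cauchy--Schwarz inequality, we find a large proportion of pairs $(h^0,h^1)$ for which all $h^\omega=(h_i^{\omega_i})_i$, $\omega\in\{0,1\}^t$, lie in $\mathcal H$, and for which
\[\big|\E_{x,\n}\,\partial_{h^0-h^1}g_\n(x)\,e(\xi x)\big|,\qquad\xi=\pm\sum_\omega(-1)^{|\omega|}\phi(h^\omega),\]
is large. This is a value of $|\Lambda|$ with a character in place $j$ and constants in the later places. So $\xi$ is major by $(*_{j-1})$. By the pigeonhole principle we may fix $\xi$ and $h^1$. Then $\phi=\sum_i\phi_i$ on a subset of $\mathcal H$ of large density, with $\phi_i$ independent of $h_i$. Therefore
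\[\E_h\Big|\E_x\partial_hg(x)e\Big(\sum_i\phi_i(h)x\Big)\Big|^2=\E_{x,h,h'}\,\partial_{h,h'}g(x)\prod_ie(-\phi_i(h)h')\]
is large. On the right, every factor except the one at $x+h_1+\dots+h_t+h'$ is independent of one of $h_1,\dots,h_t,h'$. So the expression is at most $\|g\|_{U^{t+1}}$, and the claim follows.

Finally, replace $f_s,\dots,f_2$ in turn by characters. Their frequencies are major by $(*_1)$, and $|\widehat{f_1}(-\sum\xi_v)|$ is large. The other $f_v$ are treated in the same way after shifting $z$ by $P_v(\n)$.
\end{proof}

Let $\mathbb X=(0,1]\times\widehat\Z$, and let $\mu=\mu_\infty\times\prod_p\mu_p$, a probability measure on $\mathbb X^s$. We identify $n\in[N]$ with $(n/N,n)\in\mathbb X$. A \emph{cell} $b$ of \emph{type} $(j,m)$ is the product of a dyadic interval of length $2^{-j}$ and a residue class modulo $m$. We put $|b|=2^jm$.

Let $R\asymp N^{c_1}$ be a power of $2$, where $c_1=c_1(Q)<1/10$ is sufficiently small. Let $\nu$ be a probability measure on $[N]$ with $\nu\leqslant e^L/N$. Put $f(b)=|b|\nu(b)$ and
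\[F(\tau,x)=R\sum_{n/N\in I(\tau)}\nu(n)\sum_{q\leqslant R}c_q(x-n),\]
where $I(\tau)$ is the dyadic interval of length $1/R$ containing $\tau$. All cells from now on have $2^j\leqslant R$. If $m\leqslant R$, the mean of $F$ on $b$ is exactly $f(b)$. In general, averaging $F$ over $b$ in the real coordinate and the coordinates $p\mid m$ leaves a function $F_b$ on $\prod_{p\nmid m}\Z_p$.

\begin{lemma}
Let $d_R(m)$ be the number of divisors of $m$ up to $R$. For each cell $b$, each $\tau$ and each fixed $t\geqslant2$,
\begin{equation}\label{Fmom}
\|F_b\|_2\ll e^Ld_R(m)^2,\qquad\|F(\tau,\cdot)\|_t\leqslant e^LR^{o(1)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $D\leqslant R$, and let $q$ run over any set of integers up to $R$ and coprime to $D$. Write $c_D(a-n)$ as a signed sum of terms $D'1[n\equiv a\bmod D']$ with $D'\mid D$. The large sieve on each of the resulting progressions gives
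\[\Big\|R\sum_{n/N\in I(\tau)}\nu(n)c_D(a-n)\sum_qc_q(\cdot-n)\Big\|_2\ll e^Ld_R(D).\]
Summing over $D\mid m$ gives the first bound. For the second, apply Lemma \ref{ros} to $g=F(\tau,\cdot)$ on $\prod_{p\leqslant R}\Z_p$. Every set $T$ which occurs has $C^{|T|}=R^{o(1)}$. There are $R^{o(1)}$ integers $D\leqslant R$ with a given set $U$ of prime factors. So $A_U^2=\sum_{T\supseteq U}\|g_T(x_U,\cdot)\|_2^2$ is at most $e^{2L}R^{o(1)}$ pointwise. Also $\sum_U\E A_U^2\leqslant R^{o(1)}\|g\|_2^2$, and the bound follows.
\end{proof}

\begin{proposition}\label{vanish}
There is $c_2>0$ with the following property. If $\nu$ is supported on a $Q$-free set, and $\phi_1,\dots,\phi_s$ are $1$-bounded with a common period at most $R^{1/4}$, then
\[\int\prod_v\phi_v(x_v)F(x_v)\,d\mu\ll e^{sL}R^{-c_2}.\]
\end{proposition}
\begin{proof}
On $[N]$ put $f_v=e^{-L}\phi_vN\nu$ and $f_v'=e^{-L}\phi_vF$, and multiply $f_1,f_1'$ also by $\omega_0(n/N)$. By the choice of $\omega_0$ and $\omega_1$ we have $\Lambda(f_1,\dots,f_s)=0$.

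On each interval $I(\tau)$, the function $e^{-L}F$ is a sum of at most $R^2$ characters, with bounded coefficients and periods at most $R$. Expanding in these characters shows that, with errors $O(R^{O(1)}N^{-1/3})$:
\begin{itemize}
\item $\Lambda(f_1',\dots,f_s')$ is $e^{-sL}$ times our integral;
\item fixed even moments of $e^{-L}F$ on $[N]$ agree with those on $\mathbb X$;
\item $e^{-L}(N\nu-F)$ has mean zero on the integers in each cell with $m\leqslant R$.
\end{itemize}
By the last fact, the Fourier coefficients of $f_v-f'_v$ at $R^{1/4}$-major frequencies are $O(R^{-1/2})$.

Write $\Lambda(f_1',\dots,f_s')-\Lambda(f_1,\dots,f_s)$ as a sum of $s$ terms, each containing one of the $f_v'-f_v$, and truncate all functions at height $R^{c'}$. By \eqref{Fmom} with a fixed even $t\geqslant s+2s/c'$, the discarded parts have $L^s$ norm $O(1/R)$, and are negligible by H\"older's inequality. By Lemma \ref{inverse}, what remains is $O(R^{sc'-c})$ with $c$ independent of $c'$. We take $c'=c/(2s)$, and then $c_1$ small in terms of $t$.
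\end{proof}

\section{An extremal subset}\label{secext}

If $\gamma=1/2$, put $r=2\lceil\log\log X\rceil$. If $\gamma=1$, let $r$ be a sufficiently large even constant. Implied constants never depend on $r$, and $X$ is large. Set
\[\eps=r^{-60},\qquad L=\eps^4\log X,\qquad L_1=\eps^2\log X,\qquad p_0=r^{50},\qquad y=(\eps^3\log X)^2.\]
In both cases, for each constant $C$,
\begin{equation}\label{param}
y^{1-\gamma+C/r}\ll\sqrt y\ll y^{\gamma-C/r},\qquad\sum_{1\leqslant 2^i\leqslant2y}2^{i(1-2\gamma+C/r)}\ll r.
\end{equation}
Both theorems will follow once we derive a contradiction from the existence of a $Q$-free set $\A\subset[X]$ with
\begin{equation}\label{assume}|\A|\geqslant Xe^{-L/3}.\end{equation}

Call $p$ \emph{medium} if $p_0<p\leqslant y$, and \emph{large} if $p>y$. For a set $T$ of primes write $[T]=\prod_{p\in T}p$ and $q_T=[T]^k$. Let $\nu$ be the uniform probability measure on a nonempty set $B\subset[N]$. Let $\nu_p$ be its distribution modulo $p^k$, with density $g_p=p^k\nu_p$. Writing $\D$ for relative entropy, we define
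\[\cR=\sum_{p\text{ medium}}\beta_p\D(\nu_p\|\mathrm{unif}),\qquad\beta_p=r^{-3}p^{-3/r}.\]

\begin{lemma}\label{chang}
If $N\geqslant X^{1/2}$ and $\delta=|B|/N\geqslant e^{-3L_1}$, then $\cR\leqslant\frac12\log(1/\delta)+1$.
\end{lemma}
\begin{proof}
Put $\phi_p=\min(g_p-1,1)$ and $h_p=\E(g_p-1)\phi_p$. Then $\E\phi_p^2\leqslant h_p$ and $\D(\nu_p\|\mathrm{unif})\ll h_p\log p$. Let $Y=\sum(\phi_p-\E\phi_p)$ and $H=\sum h_p=\E_\nu Y$, the sums being over medium $p\in(P,2P]$. Let $t$ be the least even integer exceeding $r\log(1/\delta)/\log P$. Since $(2P)^{(k+1)t}\leqslant N$, the $t$-th moments of $Y$ on $[N]$ and on $\widehat\Z$ differ by $O(1)$. The inequalities of H\"older and Bernstein give $H\ll\delta^{-1/t}(\sqrt{tH}+t)$, so $H\ll tP^{2/r}$. Summing over dyadic $P$ yields $\cR\ll r^{-1}(\log(1/\delta)+1)$.
\end{proof}

Consider all pairs consisting of an arithmetic progression in $[X]$ and a nonempty subset of $\A$ inside it. Identify the progression affinely with $[N]$, and the subset with a $Q$-free set $B\subset[N]$. Fix a pair which maximises
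\begin{equation}\label{pot}\log(|B|/N)+\eps\log N+\min(\cR,2L_1).\end{equation}
Comparison with $([X],\A)$ gives $\log(N/|B|)+\eps\log(X/N)\leqslant L/3+\min(\cR,2L_1)$. Hence Lemma \ref{chang} applies, and
\[N\geqslant X^{1/2},\qquad\nu\leqslant e^L/N,\qquad\cR\leqslant L.\]
We use the notation of Section \ref{secmajor} for this $\nu$. Note that $\log R\gg\log X$.

Call a cell of type $(j,m)$ \emph{regular} if $p^k\mid m$ for each prime $p>p_0$ dividing $m$. If $\nu(b)>0$, let $\nu_b$ be $\nu$ conditioned on $b$, and put
\[Z(b)=\sum_{p\text{ medium},\ p\nmid m}\beta_p\D(\nu_{b,p}\|\nu_p).\]
We also put $K_0(b)=|b|^{2\eps}2^{\#\{p\text{ medium}:\,p\mid m\}}$. Let $W$ denote the type $(r,\prod_{p\leqslant p_0}p^r)$. Its cells have $\eps\log|b|\ll r^{-9}$.

\begin{lemma}\label{extremal}
(i) If $b$ is regular, $\nu(b)>0$ and $|b|\leqslant N^{1/2}$, then
\[f(b)e^{\min(Z(b),L_1)}\ll|b|^\eps\Big(1+\prod_{p\text{ medium},\ p\mid m}g_p(b)^{\beta_p}\Big)\ll K_0(b).\]

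(ii) For medium $p$ we have $g_p\ll p^{2k\eps}$ and $\|g_p-1\|_1^2\ll\eps\log p$.

(iii) The average of $|f(b)-1|$ over the cells of type $W$ is $O(r^{-4})$.
\end{lemma}
\begin{proof}
Put $\ell(n)=\sum\beta_p\log g_p(n)$, so that $\E_\nu\ell=\cR$. Deleting a point $n$ from $B$ increases $\cR$ by at least $(\cR-\ell(n))/(|B|-1)$, and decreases $\log|B|$ by at most $1/(|B|-1)$. By maximality, $\ell\geqslant\cR-1$ on $B$. It follows that
\[\cR_b:=\sum_{p\nmid m}\beta_p\D(\nu_{b,p}\|\mathrm{unif})\geqslant Z(b)+\cR-1-\sum_{p\mid m}\beta_p\log g_p(b),\]
where the sums are over medium primes. Since $b\cap[N]$ is a progression, maximality of \eqref{pot} also gives
\begin{equation}\label{compare}
\log f(b)+\min(\cR_b,2L_1)-\cR\leqslant\eps\log|b|+O(N^{-1/2}).
\end{equation}
This proves the first inequality in (i); in the case $\cR_b>2L_1$ it gives $f(b)\ll|b|^\eps e^{-L_1}$. For cells of type $(0,p^k)$ we get $g_p\ll p^{k\eps}(1+g_p^{1/2})$. Thus $g_p\ll p^{2k\eps}$, and the second inequality in (i) follows.

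Now average \eqref{compare} with weights $\nu(b)$ over the cells of type $(0,p^k)$ or $W$. We always have $\cR_b\leqslant y$, so the cells with $\cR_b>2L_1$ are negligible. By convexity of relative entropy,
\[\sum_b\nu(b)\log f(b)\leqslant\eps\log|b|+\eps+\sum_{p\mid m}\beta_p\D(\nu_p\|\mathrm{unif}).\]
Pinsker's inequality gives the remaining assertions.
\end{proof}

\section{The contribution from medium primes}\label{secmed}

For medium $p$ let $\pi_p=(1-p^{-2})\nu_p+p^{-2}\,\mathrm{unif}$, with density $\varpi_p$. Thus $p^{-2}\leqslant\varpi_p\ll p^{2k\eps}$. For large $p$ put $\varpi_p=1$. Set
\[\theta_p=r^{11}p^{-\gamma+10/r},\qquad\rho_p=r^{-4}p^{-3/r},\qquad\eta_p=r^2p^{-\gamma+1/r}.\]
By \eqref{param}, for each constant $C$,
\begin{equation}\label{total}
\sum_{p\leqslant y}\theta_pp^{C/r}\ll r^{12}\sqrt y=r^{-48}L_1.
\end{equation}
Given a regular cell $b$ of type $(j,m)$, let $S$ be the random set which contains each medium $p\nmid m$ independently with probability $1-e^{-\theta_p}$. By \eqref{total},
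\begin{equation}\label{qS}
\E q_S^{6/r}\leqslant e^{L_1/10},\qquad\mathbb P(q_S>R^{1/2})\leqslant1/2.
\end{equation}
Let $G_{b,S}$ be the density of the distribution of $\nu_b$ modulo $q_S$ with respect to $\prod_{p\in S}\pi_p$. The next lemma expresses the near independence described in the introduction.

\begin{lemma}\label{mart}
If $b$ is regular, $\nu(b)>0$ and $|b|\leqslant R^3$, then $\E_S\E_{n\sim\nu_b}G_{b,S}(n)^{1/r}\ll K_0(b)/f(b)$.
\end{lemma}
\begin{proof}
Write $A=K_0(b)/f(b)\gg1$. Let $Z_S(n)$ be the value of $Z$ on the subcell of $b$ determined by $n\bmod q_S$. For every fixed $S$,
\begin{equation}\label{expZ}\E_{\nu_b}e^{\min(Z_S,L_1)}\ll Aq_S^\eps.\end{equation}
If $q_S\leqslant R$, this follows by averaging Lemma \ref{extremal}(i) over the subcells, since $\E g_p^{\beta_p}\leqslant1$. Otherwise it holds because $e^{L_1}\leqslant R^\eps$.

We generate $S$ in continuous time, independently of $n\sim\nu_b$. Each eligible prime $p\in(2^{i-1},2^i]$ has a Poisson clock of rate $\theta_p$ which runs during the time interval $(i-1,i]$. Let $S_t$ be the set of primes whose clocks have rung by time $t$. Then $(S_t,n\bmod q_{S_t})$ is a finite Markov chain. Put $G_t=G_{b,S_t}(n)$. When $p$ is added, the residue $x$ of $n$ modulo $p^k$ has some conditional distribution $\lambda_p$, and $G_t$ is multiplied by $u_p(x)=\lambda_p(x)/\pi_p(x)\leqslant p^{k+2}$. Therefore $G_t^{2/r}\exp(-\int_0^ta)$ is a martingale of mean one, where
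\[a(t)=\sum_p\theta_p\big(\E_{\pi_p}u_p^{1+2/r}-1\big),\]
the sum being over the primes $p\notin S_t$ whose clocks are running.

Comparing the second derivatives of $u^{1+2/r}$ and $u\log u$ on $(0,p^{k+2}]$, we find
\[\E_{\pi_p}u_p^{1+2/r}-1\leqslant p^{C/r}\D(\lambda_p\|\pi_p)\leqslant p^{C/r}\big(\D(\lambda_p\|\nu_p)+2p^{-2}\big).\]
Hence
\[\int a\leqslant O(1)+\sum_{p_0<2^i\leqslant2y}w_i\int_{i-1}^iZ_{S_t}\,dt,\qquad w_i=r^{15}2^{i(-\gamma+C/r)}.\]
Here $\sum w_i\leqslant1$ by the choice of $p_0$. Moreover
\[\log\E q_{S_i}^\eps\leqslant\sum_{p\leqslant2^i}\theta_p(p^{k\eps}-1)\ll\eps r^{12}2^{i(1-\gamma+11/r)}.\]
By \eqref{param}, we obtain $\sum_iw_i\log\E q_{S_i}^\eps\ll\eps r^{28}\leqslant1$. This is the point at which the exponent $2\gamma$ appears.

Let $\cE$ be the event that $Z_{S_t}>L_1$ for some $t$. By the Cauchy--Schwarz inequality, followed by the inequalities of H\"older and Jensen and \eqref{expZ},
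\[\big(\E\,G_{b,S}^{1/r}1_{\cE^c}\big)^2\leqslant\E\,e^{\int a}1_{\cE^c}\ll\prod_i\big(CA\,\E q_{S_i}^\eps\big)^{w_i}\ll A.\]
Given the clocks, $S_t$ takes at most $y$ values. So \eqref{expZ} and \eqref{qS} give $\mathbb P(\cE)\ll Ae^{-L_1/2}$. Since $G_{b,S}\leqslant q_S^3$, we also get $(\E\,G_{b,S}^{1/r}1_\cE)^2\ll A$.
\end{proof}

Next we convert this into a bound for a high moment. For $p\in S$ choose independent residues $z_p\bmod p^k$ with density $(1+\varpi_p)/2$. Define the nonnegative weight
\begin{equation}\label{weight}
w(n)=\prod_{p\in S}\Big(1+\rho_p\frac{p^k1[n\equiv z_p]-\varpi_p(z_p)}{1+\varpi_p(z_p)}\Big),\qquad\text{and put}\quad\cZ_b=|b|\sum_{n\in b}\nu(n)w(n).
\end{equation}
Each factor of $w(n)$ has mean one over $z_p$. Let $\E^*$ denote expectation over $S$ and $z$, restricted to the event $q_S\leqslant R$.

\begin{lemma}\label{moment}
If $b$ is regular and $|b|\leqslant R^2$, then $\E^*\cZ_b^r\leqslant(CK_0(b))^r$.
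\end{lemma}
\begin{proof}
In the notation of Lemma \ref{hyp}, we have $\cZ_b=\mathrm T\widetilde G_{b,S}$, where
\[\widetilde G_{b,S}(z)=|b|\sum_{n\in b}\nu(n)\prod_{p\in S}\frac{1+p^k1[n\equiv z_p]}{1+\varpi_p(z_p)}.\]
Let $x_p\sim\pi_p$, and let $z_p$ be either $x_p$ or a uniform residue, with equal probabilities. Then $\widetilde G_{b,S}$ is the conditional expectation of $f(b)G_{b,S}(x)$ given $z$. Take $\delta=r^{-2}$, and take norms with respect to the distribution of $z$. For $|b|\leqslant R^3$, Jensen's inequality and Lemma \ref{mart} give
\begin{equation}\label{renyi}
\E_S\|\widetilde G_{b,S}\|_{1+\delta}^r\leqslant f(b)^r\E_S\E_{\nu_b}G_{b,S}^{1/r}\leqslant(CK_0(b))^r.
\end{equation}
The norm on the left can only decrease when primes are removed from $S$.

For $U\subset S$ we have $\widetilde G_{b,S}(z_U,\cdot)\leqslant\sum_{U'\subset U}\widetilde G_{b(U'),S\setminus U}$, where $b(U')$ is the subcell on which $n\equiv z_p$ for $p\in U'$. Apply Lemma \ref{hyp}, and then \eqref{renyi} to these subcells. This gives
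\[\E^*\cZ_b^r\leqslant(CK_0(b))^r\prod_p\big(1+(8r\rho_pp^{2k\eps})^r\big).\]
Each factor in the product is at most $1+p^{-2}$.
\end{proof}

\section{The contribution from large primes}\label{seclarge}

Let $b$ be a regular cell of type $(j,m)$. For a set $T$ of primes exceeding $p_0$ and not dividing $m$, put $\eta_T=\prod_{p\in T}\eta_p$ and
\[f_{b,T}(x)=|b|\sum_{n\in b}\nu(n)\prod_{p\in T}\big(p^k1[n\equiv x\bmod p^k]-\varpi_p(x)\big).\]
Set $R_0=R^{1/r^2}$.

\begin{lemma}\label{low}
If $|b|\leqslant R$, then $\sum_{[T]\leqslant R_0}\eta_T\|f_{b,T}\|_2^2\ll K_0(b)^2$.
\end{lemma}
\begin{proof}
Fix $S$ and $z$ with $q_S\leqslant R$. Until the last paragraph, $T,U,V$ are sets of large primes not dividing $m$, and $b'$ is a subcell of $b$ obtained by fixing a residue modulo $q_V$. For $T$ disjoint from $V$, define $h_{b',T}$ in the same way as $f_{b',T}$, but with $\nu w$ in place of $\nu$. Put
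\[E(b',H)=\sum_{[T]\leqslant H}\|h_{b',T}\|_2^2.\]
Let $\kappa=(k+3)/r$, and define $\sigma$ by $y^{2\sigma}=16rL$. Let $\overline w$ be the mean of $w$ modulo $q_S$, and put
\[\Gamma=(1+\overline w^{1/r})\Big(1+\max_{[V]\leqslant R_0,\ b'}[V]^{-\kappa}\cZ_{b'}\Big).\]
Bound the $r$-th power of the maximum by a sum. Lemma \ref{moment} and $\E\overline w=1$ then give $\E^*\Gamma^2\ll K_0(b)^2$. We claim that
\begin{equation}\label{level}
\mathcal B:=\max_{H\geqslant1,\ [V]H\leqslant R_0,\ b'}\frac{E(b',H)^{1/2}}{[V]^\kappa H^{\sigma+2\kappa}}\leqslant4\Gamma.
\end{equation}

Take $b',H$ attaining the maximum. If $H\leqslant y$, then $E(b',H)=\cZ_{b'}^2$ and we are done. Otherwise let $h=\sum_{[T]\leqslant H}h_{b',T}$, and let $t$ be the least even integer with $t\geqslant\max(r,rL/\log H)$. Then $t\leqslant rL$ and $H^{2kt}\leqslant N^{1/4}$. The Fourier coefficients of $h^t$ have denominators at most $H^{kt}$, and the sum of their absolute values is at most $(H^k\|h\|_2)^t$. So on each residue class modulo $q_S$ in $b'\cap[N]$, the mean of $h^t$ is $(1+o(1))\|h\|_t^t$. By H\"older's inequality,
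\[E(b',H)=|b'|\sum_{n\in b'}\nu(n)w(n)h(n)\leqslant\cZ_{b'}^{1-1/t}(2e^L\overline w)^{1/t}\|h\|_t\leqslant2\Gamma[V]^\kappa H^{1/r}\|h\|_t.\]

We bound $\|h\|_t$ by Lemma \ref{ros}. For $U\subset T$, the function $h_{b',T}(x_U,\cdot)$ is a signed sum of the $2^{|U|}$ functions $h_{b'',T\setminus U}$, where $b''$ is obtained from $b'$ by fixing some of the residues $x_U$. Also $(16t)^{|T|}\leqslant[T]^{2\sigma}$, and likewise for $U$. So the square root of the inner sum in Lemma \ref{ros} is at most
\[H^\sigma[U]^\sigma\mathcal B\,([V][U])^\kappa(H/[U])^{\sigma+2\kappa}=\mathcal B[V]^\kappa H^{2\sigma+2\kappa}[U]^{-\kappa}.\]
Since $\kappa t\geqslant3$, we get $\|h\|_t\leqslant2\mathcal B[V]^\kappa H^{2\sigma+2\kappa}$. Hence $\mathcal B^2\leqslant4\Gamma\mathcal B$, which proves \eqref{level}.

By \eqref{param} we have $y^{\gamma-2\sigma-4\kappa-2/r}\gg\sqrt y/(rL)=r^{59}$. Thus $r\eta_p\leqslant p^{-2\sigma-4\kappa-1/r}$ for large $p$. Partial summation in \eqref{level}, with $V=\emptyset$, now gives
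\[\E^*\sum_{[T]\leqslant R_0}\eta_T\|h_{b,T}\|_2^2\ll\E^*\Gamma^2\ll K_0(b)^2.\]

Finally, expand the product \eqref{weight}. By orthogonality in $z$,
\[\E_z\|h_{b,T}\|_2^2\geqslant\sum_{T'\subset S}\|f_{b,T\cup T'}\|_2^2\prod_{p\in T'}\frac{\rho_p^2}{2(1+\max\varpi_p)}.\]
If $[T']\leqslant R_0$, then by \eqref{qS} the probability that $T'\subset S$ and $q_S\leqslant R$ is at least $\frac12\prod_{p\in T'}(\theta_p/2)$. Since $\theta_p\rho_p^2\geqslant4(1+\max\varpi_p)\eta_p$, the lemma follows.
\end{proof}

We now define $F_{b,T}$ from $F_b$ as follows. In each coordinate $p\in T$ apply the operator $g\mapsto\E[g\mid x\bmod p^k]-\varpi_p\E g$, and average out all other coordinates. The conditional expectation of $F_b$ given the residues modulo all $p^k$ is then
\begin{equation}\label{expand}\sum_TF_{b,T}\prod_{p\notin T,\ p\nmid m}\varpi_p,\end{equation}
provided that every $p\leqslant p_0$ divides $m$. We have $F_{b,T}=f_{b,T}$ whenever $mq_T\leqslant R$. Let $m_*$ be the part of $m$ composed of primes exceeding $p_0$, and put $K(b)=|b|^{2\eps}d(m_*)^2$, where $d$ is the divisor function.

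\begin{proposition}\label{key}
For every regular cell $b$, we have $\sum_T\eta_T\|F_{b,T}\|_2^2\ll K(b)^2$.
\end{proposition}
\begin{proof}
In one coordinate, for $\eta\leqslant1/2$,
\[|\E g|^2+\eta\|g-\varpi_p\E g\|_2^2\leqslant(1+2\eta\|\varpi_p-1\|_2^2)\|g\|_2^2.\]
Use this in every coordinate with $\eta=\eta_pp^{1/r}$. Since $d_R(m)\leqslant(2\log R)^{p_0}d(m_*)\leqslant e^Ld(m_*)$, it follows from \eqref{Fmom} and \eqref{total} that
\[\sum_T\eta_T[T]^{1/r}\|F_{b,T}\|_2^2\leqslant e^{L_1}d(m_*)^4.\]
This suffices if $|b|>R^{1/2}$. Otherwise it disposes of the terms with $[T]>R_0$, because $R_0^{1/r}\geqslant e^{L_1}$, and Lemma \ref{low} bounds the rest.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{power}}

We first adjust $\mu_p$ to the densities $\varpi_p$.

\begin{lemma}\label{twist}
For each medium $p$ there is a real function $\psi_p=1+\sum_v\phi_v(x_v)$ modulo $p^k$, with $\|\phi_v\|_\infty\leqslant1$ and $\sum_v\|\phi_v\|_2\leqslant\eta_p$, such that for every $v$,
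\begin{equation}\label{balance}\E\Big[\psi_p\mu_{p,k}\prod_{w\ne v}\varpi_p(x_w)\,\Big|\,x_v\Big]=1.\end{equation}
\end{lemma}
\begin{proof}
Let $\cE_v\psi=\E[\psi(\mu_{p,k}-1)\prod_{w\ne v}\varpi_p(x_w)\mid x_v]$. The number $\cE\psi=\E(\varpi_p\cE_v\psi)$ does not depend on $v$. One checks directly that \eqref{balance} follows from the equations
\[\phi_v=-\cE_v\psi_p+(1-1/s)\cE\psi_p\qquad(1\leqslant v\leqslant s).\]
Let $\phi$ be a $1$-bounded function of one variable. By Proposition \ref{local}(iii), $\|\cE_v\phi\|_2\ll p^{-\gamma+2sk\eps}$. We also have $\|\cE_v\phi\|_\infty\ll1/r$. For $\gamma=1$ this follows from the same proposition, since $p>p_0$. For $\gamma=1/2$, Lemma \ref{extremal}(ii) gives $\varpi_p\ll1$ and $\|\varpi_p-1\|_1\ll1/r$. The second bound of Proposition \ref{local}(iii) then allows us to replace each $\varpi_p$ by $1$, and also bounds what remains. So the equations define a contraction of the unit ball in the supremum norm, and its fixed point has the required properties.
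\end{proof}

For large $p$, \eqref{balance} holds with $\psi_p=1$ by translation invariance. We shall obtain contradictory estimates for
\[\cI=\int\prod_{p\text{ medium}}\psi_p\cdot\prod_vF(x_v)\,d\mu.\]

\begin{lemma}\label{upper}We have $\cI=o(1)$ as $X\to\infty$.\end{lemma}
\begin{proof}
Write $\psi_p=m_p+\psi_p^0$ with $m_p=\int\psi_p\,d\mu_p$. Both $|m_p-1|$ and $\|\psi_p^0\|_{L^2(\mu_p)}$ are at most $\eta_p$. Then $\prod\psi_p$ is the sum over $T$ of the orthogonal terms $\prod_{p\in T}\psi_p^0\prod_{p\notin T}m_p$. Let $R_1=R^{\min(c_2/4,\,1/(4k))}$. By Proposition \ref{vanish} and \eqref{total}, the terms with $[T]\leqslant R_1$ contribute $O(e^{L_1}R_1^2R^{-c_2})$. The sum of the other terms has squared $L^2(\mu)$ norm at most
\[R_1^{-1/4}\prod_p(m_p^2+\eta_p^2p^{1/4})\leqslant e^{L_1}R_1^{-1/4}.\]
By \eqref{Fmom}, it contributes at most $e^{L_1}R_1^{-1/8}R^{o(1)}$. Since $L_1\ll\eps^2\log R$, both contributions tend to zero.
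\end{proof}

\begin{lemma}\label{lower}We have $\cI\geqslant1/2$.\end{lemma}
\begin{proof}
Put $k_p=r$ at $\infty$ and at the primes $p\leqslant p_0$, and $k_p=k$ elsewhere. At each place write $\mu_p=\mu_{p,k_p}+\sum_{j>k_p}(\mu_{p,j}-\mu_{p,j-1})$. Only finitely many terms contribute to $\cI$. On multiplying out, we obtain $\cI=\sum_{\mathfrak m}\cI_{\mathfrak m}$, indexed by types $\mathfrak m$ of regular cells. The type $\mathfrak m$ has exponent $j$ at each place where a difference of level $j$ is chosen, and agrees with $W$ elsewhere. Call the former places \emph{deep}. Let $K$ be the common value of $K(b)$ on the cells of type $\mathfrak m$.

In $\cI_{\mathfrak m}$, insert the expansion \eqref{expand} for each of the $s$ factors $F$, with sets $T_1,\dots,T_s$. Consider a prime $p>p_0$ which is not deep. By \eqref{balance}, it contributes the factor $1$ if it lies in no $T_v$. If it lies in exactly one $T_v$, the term vanishes, since $F_{b,T_v}$ has mean zero in the coordinate $p$. If it lies in at least two, we may replace $\psi_p\mu_{p,k}$ by $\psi_p(\mu_{p,k}-1)$, because $\psi_p$ is a sum of functions of one variable.

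Split $\mu_{p,k}-1$, and the differences at the deep places, into their two parts $\Theta'$ and $\Theta''$. The measures $\mu_{p,r}$ at the other places of $W$ are probability measures, and we treat them like $\Theta''$. Fix a choice of part at each deep place. Write each cell as $b=(b',b'')$, where $b'$ consists of the components at which $\Theta'$ is chosen, and fix $b_1'',\dots,b_s''$. Our bounds will be uniform in these choices.

For each prime $p>p_0$ which is not deep, choose $(x_{1,p},\dots,x_{s,p})$ at random according to the normalisation of $|\Theta_p''|$, or uniformly if $\Theta''_p=0$. Each $x_{v,p}$ is uniform. For $D\subset T$, let $a_v(T,D)$ be the $L^2$ norm of $F_{(b',b_v''),T}(x)$ in the variables $b'$ and $x_{T\setminus D}$, when $x_p=x_{v,p}$ for $p\in D$. Bounds of the form \eqref{bil} multiply under tensor products, since the partition is the same at all places. Hence the term with sets $T_v$, in which $\Theta''$ is chosen on $D\subset\bigcup T_v$, is at most
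\begin{equation}\label{term}
\lambda(\mathfrak m)\prod_{p\in\bigcup T_v}\lambda_p\cdot\E\prod_va_v(T_v,D\cap T_v).
\end{equation}
Here $\lambda_p=Cp^{-\gamma+2sk\eps}\leqslant1$ accounts for Proposition \ref{local}(ii) and for the factors $\psi_p$ and $\varpi_p$, while $\lambda(\mathfrak m)=\prod_{\text{deep}}Cp^{-2-c_0j}$.

To sum \eqref{term}, let $\xi_p,\zeta_p$ be independent centred Poisson variables with parameter $\lambda_p$. Their moments of orders $2,\dots,s$ are at least $\lambda_p$, and the corresponding absolute moments are $O(\lambda_p)$. Write $\xi_T=\prod_{p\in T}\xi_p$, and similarly for $\zeta$ and $\lambda$. Put
\[Y_v=\sum_{T\ne\emptyset}\sum_{D\subset T}\xi_{T\setminus D}\zeta_D\,a_v(T,D),\qquad a_v=a_v(\emptyset,\emptyset).\]
By Proposition \ref{key}, $a_v\ll K$. The sum of \eqref{term} over all terms with $\bigcup T_v\ne\emptyset$ is at most
\[\lambda(\mathfrak m)\Big(\E\prod_v(a_v+Y_v)-\prod_va_v\Big),\]
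since every term in the expansion of this expectation is nonnegative.

Apply Lemma \ref{ros} to $Y_v$, with the coordinates $(\xi_p,\zeta_p,x_{v,p})$. It gives
\[\|Y_v\|_s^s\leqslant\sum_{D\subset U}C^{|U|}\lambda_U\,\E B_{U,D}^s,\qquad B_{U,D}^2=\sum_{T\supseteq U,\ T\ne\emptyset}C^{|T\setminus U|}\lambda_{T\setminus U}\,a_v(T,D)^2.\]
For fixed $x_U$, the function $F_{b,T}(x_U,\cdot)$ equals $\sum_{U'\subset U}F_{b(U'),T\setminus U}\prod_{p\in U\setminus U'}(-\varpi_p(x_p))$, where $b(U')$ is the subcell determined by $x_{U'}$. So Proposition \ref{key}, applied to these subcells, gives $B_{U,D}\ll K\prod_{p\in U}Cp^{2k\eps}$ pointwise. We use this for $s-2$ factors of $B_{U,D}^s$ and average the remaining two. Since $C\lambda_pp^{2sk\eps}\leqslant\eta_p/r$, a second application of Proposition \ref{key} yields
\[\|Y_v\|_s^s\ll K^{s-2}\,\E_{b'}\sum_{T\ne\emptyset}\prod_{p\in T}(C\lambda_pp^{2sk\eps})\cdot\|F_{b,T}\|_2^2\ll K^s/r.\]

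By H\"older's inequality, and after enlarging the constant in $\lambda(\mathfrak m)$ to allow for the choice of parts, we obtain $\cI_{\mathfrak m}\ll\lambda(\mathfrak m)K^s$. As $K\ll\prod_{\text{deep}}p^{2\eps j}(j+1)^2$, it follows that
\[\sum_{\mathfrak m\ne W}|\cI_{\mathfrak m}|\ll\prod_{p\leqslant\infty}\Big(1+\sum_{j>k_p}Cp^{-2-c_0j/2}\Big)-1\ll1/r.\]
For $\mathfrak m=W$ we have $K\ll1$, so the terms with $\bigcup T_v\ne\emptyset$ contribute $O(r^{-1/s})$. The remaining term is $\int\prod_vf(b_v)\,d\mu$, where $b_v$ is the cell of type $W$ containing $x_v$. Now $\prod_vf(b_v)\geqslant1-\sum_v|f(b_v)-1|$, and the one-variable marginals of $\mu$ have bounded densities. By Lemma \ref{extremal}(iii), this term is at least $1-O(r^{-4})$. Thus $\cI\geqslant1-O(r^{-1/s})\geqslant1/2$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{power}]
Lemmas \ref{upper} and \ref{lower} are incompatible for large $X$, so \eqref{assume} is false. Every $Q$-free set $\A\subset[X]$ therefore satisfies
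\[|\A|\leqslant X\exp\big(-\tfrac13r^{-240}\log X\big)\]
once $X$ is large in terms of $Q$. With $r=2\lceil\log\log X\rceil$ this gives Theorem \ref{main}, and with $r=r(Q)$ it gives Theorem \ref{power}.
\end{proof}

\end{document}
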